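\documentclass[12pt, reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{enumerate}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\diam}{\operatorname{diam}}
\newcommand{\dis}{\operatorname{d}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\scal}{\operatorname{scal}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\sn}{\operatorname{sn}}
\newcommand{\av}{\operatorname{av}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\Sph}{\mathbf{S}}

\begin{document}
\title[Pinching the average scalar curvature]
{Almost Flat Manifold Theorem and Sphere Theorem for the Average Scalar Curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

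\begin{abstract}
We prove that in Gromov's almost flat manifold theorem the upper bound on the sectional curvature can be replaced by an upper bound on the average of the scalar curvature. No assumption on the volume is made. The result is local: wherever the scale invariant average of the scalar curvature is small, collapsing under a lower curvature bound reduces to collapsing with bounded curvature. For closed $n$-manifolds with sectional curvature at least $1$ we obtain a reverse Bishop inequality. It shows that the universal cover is homeomorphic to a sphere if the average scalar curvature is less than $n^2-1$. The proofs rest on a signed count of the geodesics of index zero and one.
\end{abstract}
\maketitle

\section{Introduction}\label{sec:intro}
The theory of collapsing with bounded sectional curvature \cite{CG1990, CFG1992} is built on the following theorem of Gromov and Ruh.

\begin{theorem}[Almost Flat Manifold Theorem, \cite{Gro1978, Ruh1982}]\label{thm:GR}
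There is $\varepsilon(n)>0$ such that a closed connected Riemannian $n$-manifold with $|\sec|\cdot\diam^2\le\varepsilon(n)$ is diffeomorphic to an infranilmanifold.
\end{theorem}

Under a lower curvature bound alone, collapsing is much less understood. One rescales the manifolds and studies the limits, which are nonnegatively curved Alexandrov spaces. This was carried out in dimension three by Shioya and Yamaguchi \cite{SY2000}. With dimension four in view, Ge \cite{Ge2010} proved that the topologically regular open $4$-dimensional limits are disk bundles over their souls. It is natural to look, in every dimension, for a simple quantity that tells where such an analysis is needed and where the theory for bounded curvature already applies. We show that the average of the scalar curvature is such a quantity.

Several extensions of Theorem \ref{thm:GR} are known. Dai, Petersen and Wei \cite{DPW2000} assume that the curvature tensor is small in $L^p$ with $p>n/2$. Chen, Wei and Ye \cite{CWY2022} treat $p=n/2$, with the smallness measured against a Sobolev constant. Under a lower Ricci bound, Huang, Kong, Rong and Xu \cite{HKRX2020} assume that the universal cover does not collapse, and Kapovitch \cite{Kap2021} keeps the upper sectional bound. Our hypothesis corresponds to $p=1$, and the main point is to deduce noncollapsing of a cover from it.

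In positive curvature, the problem of pinching the sectional curvature against the scalar curvature was raised by Yau \cite{Yau1993}. The model is $\CP^{n/2}$, which has $\sec\ge1$ and $\scal=n(n+2)$.

\begin{theorem}[\cite{GX2012}]\label{thm:GX}
A closed connected $n$-manifold, $n\ge4$, with $\scal<(n^2-n+6)\min\sec$ at each point is diffeomorphic to a spherical space form.
\end{theorem}

For the topological conclusion, Li \cite{Li2025} raised the constant to $n^2-n+12$.

We write $\av_Af=\vol(A)^{-1}\int_Af$. Our main result is as follows.

\begin{theorem}[Main Theorem]\label{thm:main}
For each $n\ge3$ there is $\varepsilon=\varepsilon(n)>0$ with the following property. Let $M^n$ be a closed connected Riemannian manifold with diameter $D$ and universal cover $\widetilde M$, and put $\bar s=\av_M\scal$.
\begin{enumerate}[{\rm (1)}]
\item If $D^2\sec\ge-\varepsilon$ and $D^2\bar s\le\varepsilon$, then $M$ is diffeomorphic to an infranilmanifold.
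\item If $\sec\ge1$, then
\begin{equation}\label{eq:bishop}
\frac{\vol(\widetilde M)}{\vol(\Sph^n)}\ \ge\ 1-\frac{\bar s-n(n-1)}{2(n-1)}.
\end{equation}
\item If $\sec\ge1$ and $\bar s<(n-1)(n+2)$, then $\pi_2(M)=0$.
\item If $\sec\ge1$ and $\bar s<n^2-1$, then $\widetilde M$ is homeomorphic to $\Sph^n$.
\item If $\sec\ge1$ and $\bar s\le n(n-1)+\varepsilon$, then $M$ is diffeomorphic to a spherical space form.
\end{enumerate}
\end{theorem}

Ricci flat K3 surfaces show that in (1) the sectional curvature cannot be replaced by the Ricci curvature. Round spheres of curvature slightly larger than $1$ show that the coefficient $1/(2(n-1))$ in \eqref{eq:bishop} is optimal. In (4) the excess $\bar s-n(n-1)$ may be any number less than $n-1$. The excess of $\CP^{n/2}$ is $3n$, so this is the correct order of growth in $n$. The results quoted above allow an excess of $6$ or $12$, although they only require pinching at each point separately. We do not determine the best constants in (3) and (4).

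Part (1) is a consequence of a local statement.

\begin{theorem}[Smoothing Theorem]\label{thm:smooth}
For $n\ge3$ and $\delta\in(0,1)$ there are $\varepsilon,K>0$ with the following property. Let $(M^n,g)$ be complete and let $U\subset M$ be open. Suppose that for every $p\in U$
\[
\sec\ge-\varepsilon\ \text{ on }B(p,1),\qquad \av_{B(p,1)}\scal\le\varepsilon .
\]
Then $U$ carries a smooth metric $\tilde g$ with $(1-\delta)g\le\tilde g\le(1+\delta)g$ and $|\sec_{\tilde g}|\le K$.
\end{theorem}

The average is controlled at one scale only, and the balls may be arbitrarily collapsed. This gives the criterion announced above.

\begin{cor}\label{cor:F}
For $n\ge3$ there are $\varepsilon,v>0$ with the following property. Let $M^n$ be closed and $r>0$. Suppose that $r^2\sec\ge-\varepsilon$ and $\vol B(p,r)\le vr^n$ for all $p$. Then either $M$ admits an $F$-structure of positive rank, or $r^2\av_{B(p,r)}\scal>\varepsilon$ for some $p\in M$.
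\end{cor}

Lott \cite{Lott2000} asked whether an almost nonnegatively curved spin manifold has vanishing $\hat A$-genus. We do not settle this question, but any integrability of the scalar curvature beyond $L^1$ suffices.

\begin{cor}\label{cor:psc}
For $n\ge3$, $p>1$ and $\Lambda>0$ there is $\varepsilon>0$ with the following property. Let $(M^n,g)$ be closed and connected, with $\diam=1$, $\sec\ge-\varepsilon$ and $\av_M|\scal|^p\le\Lambda$. Then $M$ is diffeomorphic to an infranilmanifold, or $g$ is conformal to a metric of positive scalar curvature. In particular $\hat A(M)=0$ if $M$ is spin.
\end{cor}

Our main tool is Proposition \ref{prop:jacobian}. It bounds the signed Jacobian of the exponential map from below, along geodesics of index zero or one, by an expression that is \emph{linear} in the Ricci curvature. The Morse inequalities turn this into a lower bound for the number of components of path spaces, and Liouville's theorem turns the Ricci curvature into the scalar curvature. Counting geodesics by integrating the Jacobian goes back to Berger and Bott \cite{BB1962}, and averaging over the geodesic flow is the method of Green's inequality \cite{Green1963}. Petrunin \cite{Petr2008} proved an upper bound for the integral of the scalar curvature under a lower sectional bound. Its relation to the volume ratio of open nonnegatively curved manifolds was recently studied in \cite{JL2026, Hu2026}.

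\section{Counting geodesics of index zero and one}\label{sec:count}
In this section $M^n$ is complete and connected. For $\kappa\in\RR$, let $\sn$ be the solution of $\sn''+\kappa\sn=0$ with $\sn(0)=0$ and $\sn'(0)=1$. Let $V_\kappa(r)$ be the volume of an $r$-ball in the simply connected $n$-dimensional space of constant curvature $\kappa$, and put $\omega_n=V_0(1)$.

Let $\gamma:[0,r]\to M$ be a unit speed geodesic. Suppose that $\sec\ge\kappa$ along $\gamma$ and $\kappa r^2<\pi^2$. In a parallel orthonormal frame of the normal bundle, the Jacobi operator of $\gamma$ is $\kappa+Q(t)$, where $Q(t)$ is a nonnegative symmetric matrix of size $n-1$. For $z\in\mathbb C$ define $A_z(t)$ by
\[
A_z''+(\kappa+zQ)A_z=0,\qquad A_z(0)=0,\quad A_z'(0)=I .
\]
Thus $|\det A_1(r)|$ is the Jacobian of the exponential map in polar coordinates. Put $w(\gamma)=\det A_1(r)$ if the Morse index of $\gamma$ is at most one, and $w(\gamma)=0$ otherwise. Put also
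\[
T(\gamma)=\int_0^r\frac{\sn(t)\sn(r-t)}{\sn(r)}\,\bigl(\Ric(\gamma',\gamma')-(n-1)\kappa\bigr)\,dt\ \ge0 .
\]

\begin{prop}\label{prop:jacobian}
We have $w(\gamma)\ge\sn(r)^{n-1}\,(1-T(\gamma))$. If the endpoints of $\gamma$ are not conjugate, then $w(\gamma)>0$ when the index is zero and $w(\gamma)<0$ when it is one.
\end{prop}

\begin{proof}
We use a product formula of the kind found in \cite{GY1960}. The function $f(z)=\sn(r)^{1-n}\det A_z(r)$ is entire and $f(0)=1$. Gronwall's inequality gives $|f(z)|\le C\exp(C|z|^{1/2})$.

If $f(z)=0$, there is a nonzero solution of $Y''+(\kappa+zQ)Y=0$ vanishing at $0$ and at $r$. It satisfies
\begin{equation}\label{eq:eigen}
z\int_0^r\langle QY,Y\rangle\,dt=\int_0^r\bigl(|Y'|^2-\kappa|Y|^2\bigr)\,dt>0 ,
\end{equation}
because $\kappa r^2<\pi^2$. So all zeros of $f$ are real and positive. Since $f$ has order less than one, Hadamard's factorization theorem gives
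\[
f(z)=\prod_j(1-\lambda_jz),\qquad \lambda_1\ge\lambda_2\ge\dots>0,
\]
where the product may be finite or empty. By variation of constants,
\[
\partial_zA_z(r)\big|_{z=0}=-\int_0^r\sn(r-t)\,Q(t)\,\sn(t)\,dt .
\]
Therefore $\sum_j\lambda_j=-f'(0)=T(\gamma)$.

The right hand side of \eqref{eq:eigen} defines an inner product on the $H^1$ fields vanishing at both ends. With respect to it, the form $\int\langle QY,Y\rangle$ is given by a compact nonnegative operator. By the spectral theorem, the index of $\gamma$ equals
\begin{equation}\label{eq:index}
\sum_{0<z<1}\dim\ker A_z(r).
\end{equation}

We claim that a zero $z$ of $f$ is simple if $\ker A_z(r)$ is one-dimensional. Let $\xi$ span this kernel, and put $Y=A_z\xi$ and $Z=(\partial_zA_z)\xi$. The matrix $A_z^TA_z'$ is symmetric, so the nonzero vector $Y'(r)$ spans the orthogonal complement of the image of $A_z(r)$. Hence $f'(z)$ is a nonzero multiple of $\langle Z(r),Y'(r)\rangle$. From $Z''+(\kappa+zQ)Z=-QY$ we get
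\[
\bigl(\langle Z,Y'\rangle-\langle Z',Y\rangle\bigr)'=\langle QY,Y\rangle .
\]
So $\langle Z(r),Y'(r)\rangle=\int\langle QY,Y\rangle>0$ by \eqref{eq:eigen}, and the claim follows.

If the endpoints are conjugate, or if the index is at least two, then $\lambda_1\ge1$. In this case $T(\gamma)\ge1$ and $w(\gamma)=0$, so the inequality holds. In the remaining cases $w(\gamma)=\sn(r)^{n-1}f(1)$ and no $\lambda_j$ equals $1$.

If the index is zero, then all $\lambda_j<1$. So $f(1)>0$, and $f(1)\ge1-\sum_j\lambda_j=1-T(\gamma)$.

If the index is one, then \eqref{eq:index} and the claim give $\lambda_1>1$ and $\lambda_j<1$ for $j\ge2$. Hence
\[
0>f(1)=(1-\lambda_1)\prod_{j\ge2}(1-\lambda_j)\ge1-\lambda_1\ge1-T(\gamma). \qedhere
\]
\end{proof}

Fix $x\in M$. Let $c_j(y,r)$ be the number of geodesics from $x$ to $y$ with index $j$ and length less than $r$. For a vector $\theta$ in the unit sphere $S_x\subset T_xM$, let $\gamma_{\theta,t}$ be the geodesic with initial vector $\theta$ and length $t$. Suppose that $\sec\ge\kappa$ on $B(x,L)$ and $\kappa L^2\le\pi^2$, and define
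\begin{equation}\label{eq:E}
E(x,L)=\int_{S_x}\int_0^L\sn(t)^{n-1}\,T(\gamma_{\theta,t})\,dt\,d\theta .
\end{equation}

\begin{prop}\label{prop:count}
For $0\le r\le L$ we have
\[
\int_M\bigl(c_0(y,r)-c_1(y,L)\bigr)\,dy\ \ge\ V_\kappa(r)-E(x,L).
\]
\end{prop}

\begin{proof}
By the area formula for $\exp_x$, the left hand side equals
\[
\int_{S_x}\Bigl(\int_0^rw(\gamma_{\theta,t})\,dt+\int_r^L\min\{w(\gamma_{\theta,t}),0\}\,dt\Bigr)d\theta .
\]
By Proposition \ref{prop:jacobian}, the first integrand is at least $\sn(t)^{n-1}(1-T)$ and the second is at least $-\sn(t)^{n-1}T$.
\end{proof}

All paths below are rectifiable. We call two paths \emph{$L$-homotopic} if they are joined by a homotopy with fixed endpoints in which the supremum of the lengths is less than $L$. A loop is \emph{$L$-trivial} if it is $L$-homotopic to the constant loop. Replacing paths by broken geodesics of constant speed, one sees that the $L$-homotopy classes of paths from $x$ to $y$ correspond to the components of the space of paths $[0,1]\to M$ from $x$ to $y$ with energy $\int|\gamma'|^2<L^2$.

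For $r\le L$, let $b(y,r,L)$ be the number of $L$-homotopy classes of paths from $x$ to $y$ that contain a path of length less than $r$. For almost every $y$ we have
\begin{equation}\label{eq:morse}
c_0(y,r)-c_1(y,L)\ \le\ b(y,r,L)\ \le\ c_0(y,r).
\end{equation}
Indeed, for almost every $y$ the path space above has the homotopy type of a finite complex with $c_j(y,L)$ cells of dimension $j$, see \cite[\S16]{Mil1963}. So it has at least $c_0(y,L)-c_1(y,L)$ components. The minimum of the energy on each component is attained at a geodesic of index zero. This gives the upper bound in \eqref{eq:morse}. It also shows that at most $c_0(y,L)-c_0(y,r)$ components contain no path of length less than $r$, which gives the lower bound.

\section{Construction of the local cover}\label{sec:cover}
In this section we unwrap a ball by means of short homotopies, in the spirit of \cite{Gro1978, BK1981}. Without an upper curvature bound, the relation of being joined by a short homotopy need not behave well under composition of paths. The next lemma removes this difficulty. If a short loop could be contracted only through long loops, it would force many geodesics of index one.

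\begin{lemma}\label{lem:gap}
Let $M$ be complete. Suppose that $\sec\ge\kappa$ on $B(x,L)$, where $\kappa\le0$, and that $E(x,L)<\omega_n/2$. Let $\sigma$ be a loop at $x$ of length less than $\ell\le L-1$. If $\sigma$ is $(L-1)$-trivial, then it is $(\ell+2)$-trivial.
\end{lemma}

\begin{proof}
Suppose that $\sigma$ is not $(\ell+2)$-trivial. Let $\alpha$ be a path from $x$ to $y$ of length less than $1$. The paths $\sigma\alpha$ and $\alpha$ are $L$-homotopic. They are not $(\ell+1)$-homotopic, since otherwise
\[
\sigma\simeq\sigma\alpha\alpha^{-1}\simeq\alpha\alpha^{-1}\simeq x
\]
would be an $(\ell+2)$-homotopy. Thus every $L$-homotopy class containing a path of length less than $1$ contains at least two $(\ell+1)$-homotopy classes. Hence
\[
b(y,\ell+1,\ell+1)\ \ge\ b(y,\ell+1,L)+b(y,1,L).
\]
By \eqref{eq:morse} it follows that $c_0(y,1)-2c_1(y,L)\le0$ for almost every $y$. On the other hand, adding the cases $r=1$ and $r=0$ of Proposition \ref{prop:count} gives
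\[
\int_M\bigl(c_0(y,1)-2c_1(y,L)\bigr)\,dy\ \ge\ \omega_n-2E(x,L)>0 .
\]
This is a contradiction.
\end{proof}

\begin{prop}\label{prop:cover}
For $n\ge3$, $R\ge100$ and $\eta\in(0,1)$ there is $\varepsilon>0$ with the following property. Let $M^n$ be complete and $p\in M$. Suppose that $\sec\ge-\varepsilon$ on $B(p,20R)$ and $\av_{B(p,20R)}\scal\le\varepsilon$. Then there are a Riemannian manifold $N=B(\tilde x,R)$ and a local isometry $\pi:N\to M$ with $\pi(\tilde x)\in B(p,1)$ such that:
\begin{enumerate}[{\rm (1)}]
\item The closed balls about $\tilde x$ of radius less than $R$ are compact.
\item $\sec_N\ge-\eta R^{-2}$ and $\vol(N)\ge(1-\eta)\omega_nR^n$.
\item Let $y\in B(\tilde x,3)$, and let $\alpha,\beta$ be paths in $M$ of length less than $10$ from $\pi(y)$ to a common endpoint. Their lifts at $y$ have the same endpoint if and only if $\alpha\beta^{-1}$ is $5R$-trivial.
\end{enumerate}
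\end{prop}

\begin{proof}
Put $\kappa=-\varepsilon$ and $L=10R+1$, and assume $\varepsilon\le\eta R^{-2}$. In this proof $C$ denotes constants depending only on $n$ and $R$.

The function $q(\theta)=\Ric(\theta,\theta)+(n-1)\varepsilon$ is nonnegative on the unit tangent bundle of $B(p,20R)$. If $\Phi_t$ denotes the geodesic flow, then for $x\in B(p,1)$
\[
E(x,L)\le C\int_0^L\int_{S_x}q(\Phi_t\theta)\,d\theta\,dt .
\]
Liouville's theorem and the Bishop--Gromov inequality now give
\[
\int_{B(p,1)}E(x,L)\,dx\le C\int_{B(p,20R)}\bigl(\scal+n(n-1)\varepsilon\bigr)\le C\varepsilon\vol B(p,1).
\]
So for small $\varepsilon$ we can choose $x\in B(p,1)$ with $E(x,L)<\eta\,\omega_n/2$. By Lemma \ref{lem:gap}:
\begin{equation}\label{eq:gap}
\text{a $10R$-trivial loop at $x$ of length $<2R$ is $(2R+2)$-trivial.}
\end{equation}

For paths $\alpha,\beta$ from $x$ of length less than $R$, write $\alpha\sim\beta$ if they have the same endpoint and $\alpha\beta^{-1}$ is $10R$-trivial. This relation is reflexive and symmetric. It is also transitive. Indeed, if $\alpha\sim\beta\sim\gamma$, deform $\alpha\gamma^{-1}$ to $(\alpha\beta^{-1})(\beta\gamma^{-1})$ and contract the two factors in turn using \eqref{eq:gap}. All lengths stay below $4R+2$.

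Let $N$ be the set of equivalence classes, let $\pi$ be the endpoint map, and let $\tilde x$ be the class of the constant path. We topologize $N$ as in the construction of the universal cover. Given $\alpha$, take a convex ball $B$ about its endpoint, of radius less than $\min\{1,R-\operatorname{length}(\alpha)\}$. Let $\tau_z$ be the radial segment to $z\in B$, and put $O(\alpha,B)=\{[\alpha\tau_z]:z\in B\}$.

A homotopy that slides the endpoint of a radial segment changes lengths by a small amount, which \eqref{eq:gap} absorbs. So the sets $O(\alpha,B)$ form a basis of a topology in which $\pi$ is a local homeomorphism. If $\alpha$ and $\beta$ have the same endpoint and $\alpha\tau_z\sim\beta\tau_z$, then $\alpha\sim\beta$. Hence $N$ is Hausdorff. We give $N$ the metric pulled back by $\pi$.

Every path $\alpha$ from $x$ of length less than $R$ lifts to a path from $\tilde x$ to $[\alpha]$. So $N=B(\tilde x,R)$, and $\exp_{\tilde x}$ is defined on the open ball of radius $R$. The proof of the Hopf--Rinow theorem now gives (1).

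If $\alpha\sim\beta$, then $\alpha\simeq\alpha\beta^{-1}\beta\simeq\beta$ is an $L$-homotopy, by \eqref{eq:gap}. So $\pi^{-1}(y)$ has at least $b(y,R,L)$ points. By \eqref{eq:morse} and Proposition \ref{prop:count},
\[
\vol(N)\ge V_\kappa(R)-E(x,L)\ge(1-\eta)\omega_nR^n .
\]
This proves (2).

For (3), write $y=[\tau]$, where $\tau$ has length less than $3$. The two lifts have the same endpoint exactly when $\sigma=\tau\alpha\beta^{-1}\tau^{-1}$ is $10R$-trivial. If $\alpha\beta^{-1}$ is $5R$-trivial, then $\sigma$ is $(5R+6)$-trivial. Conversely, if $\sigma$ is $10R$-trivial, then it is $(2R+2)$-trivial, and so $\alpha\beta^{-1}\simeq\tau^{-1}\sigma\tau$ is $(2R+8)$-trivial.
\end{proof}

The condition in (3) does not involve $x$ or the choice of the lift $y$. This has the following consequence. Let $N$ and $N'$ be two covers given by the proposition for the same $R$, possibly equal. Suppose that $y\in B(\tilde x,3)$ and $y'\in B(\tilde x',3)$ lie over the same point of $M$. Then lifting paths defines a Riemannian isometry
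\begin{equation}\label{eq:transition}
B(y,10)\longrightarrow B(y',10)
\end{equation}
which takes $y$ to $y'$ and commutes with the projections to $M$. It preserves the distances between points of $B(y,5)$.

\section{Smoothing theorem}\label{sec:smooth}
We smooth the local covers by a construction that commutes with the isometries \eqref{eq:transition}. The idea of smoothing through a map to $L^2$ is taken from \cite{Abr1988, PWY1999}. The way we replace the image by a smooth submanifold follows the treatment of cloudy manifolds in \cite{KL2014}.

Fix a smooth nonincreasing function $\varphi:[0,\infty)\to[0,\infty)$ which is constant near $0$, vanishes on $[1,\infty)$, and satisfies $\int_{\RR^n}\varphi'(|z|)^2dz=n$. Let $N$ satisfy (1) and (2) of Proposition \ref{prop:cover}. Put $H=L^2(N)$ and define
\[
\iota:B(\tilde x,6)\to H,\qquad \iota(y)=\varphi(\dis(y,\cdot)).
\]
Cut loci have measure zero. So by dominated convergence $\iota$ is of class $C^1$, and
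\begin{equation}\label{eq:diota}
d\iota_y(v)(z)=-\varphi'(\dis(y,z))\,\langle v,\uparrow_y^z\rangle ,
\end{equation}
where $\uparrow_y^z$ is the initial direction of a shortest geodesic from $y$ to $z$. Let $P_y$ be the orthogonal projection of $H$ onto the image of $d\iota_y$.

\begin{lemma}\label{lem:embed}
For $n\ge3$ and $\tau\in(0,1/2)$ there are $\lambda\in(0,1/100)$, $R\ge100$ and $\eta\in(0,1)$ such that for every such $N$ and all $y,y'\in B(\tilde x,5)$:
\begin{enumerate}[{\rm (1)}]
\item $(1-\tau)|v|\le\|d\iota_y(v)\|\le(1+\tau)|v|$ for all $v\in T_yN$.
\item If $\dis(y,y')\le11\lambda$, then $\|P_y-P_{y'}\|\le\tau$.
\item If $\|\iota(y)-\iota(y')\|\le10\lambda$, then $\dis(y,y')\le11\lambda$.
\end{enumerate}
\end{lemma}

\begin{proof}
The corresponding map $\iota_0:\RR^n\to L^2(\RR^n)$ is a smooth isometric immersion, equivariant under Euclidean motions. The norm $\|\iota_0(y)-\iota_0(y')\|$ is a continuous function of $t=|y-y'|$. It is positive for $t>0$, constant for $t\ge2$, and equal to $t+o(t)$ as $t\to0$. So we can fix $\lambda$ such that (1)--(3) hold for $\iota_0$ with strict inequalities in their conclusions (for $v\ne0$).

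Suppose that the lemma fails for this $\lambda$. Take counterexamples $N_i$, $y_i$, $y_i'$ with $R_i\to\infty$ and $\eta_i\to0$. By the Bishop--Gromov inequality, $\vol B(\tilde x_i,r)\to\omega_nr^n$ for every $r$. A subsequence of $(N_i,\tilde x_i)$ converges to a complete nonnegatively curved Alexandrov space, and the volume measures converge to its $n$-dimensional Hausdorff measure \cite{BGP1992}. The balls about the base point of the limit have Euclidean volume, so the limit is $\RR^n$. We may assume $y_i\to y$ and $y_i'\to y'$.

Let $z_i\to z\ne y$ and $u_i\to u\ne y$. Toponogov's theorem gives $\liminf\angle z_iy_iu_i\ge\angle zyu$ for any choice of shortest geodesics. Choose $u_i^*\to 2y-u$. The same inequality holds for the pairs $(z_i,u_i^*)$ and $(u_i,u_i^*)$. The three Euclidean angles add up to $2\pi$, while the three angles at $y_i$ add up to at most $2\pi$. Hence $\angle z_iy_iu_i\to\angle zyu$.

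It follows that we can identify $T_{y_i}N_i$ isometrically with $\RR^n$ in such a way that $\uparrow_{y_i}^{z_i}\to(z-y)/|z-y|$ whenever $z_i\to z\neq y$. We do the same at $y_i'$. Recall that $\varphi'$ vanishes near $0$. By \eqref{eq:diota} and the convergence of measures, the Gram matrix of the $2n$ vectors $d\iota_{y_i}(e_a)$, $d\iota_{y_i'}(e_b)$ converges to the corresponding matrix for $\iota_0$. Likewise $\|\iota(y_i)-\iota(y_i')\|\to\|\iota_0(y)-\iota_0(y')\|$. The quantities in (1) and (2) depend continuously on this Gram matrix. So (1)--(3) hold for large $i$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:smooth}]
Let $\tau>0$ be small in terms of $n$ and $\delta$. Take $\lambda,R,\eta$ from Lemma \ref{lem:embed}, and then $\varepsilon$ from Proposition \ref{prop:cover}. Multiply all distances in $M$ by $20R$. Then Proposition \ref{prop:cover} applies at every $p\in U$. Let $N$ be one of the resulting covers and put $F=\iota/\lambda$. In this proof $C$ denotes constants depending only on $n$.

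\emph{Step 1: averaging.} Fix a smooth function $\chi:\RR\to[0,1]$ which equals $1$ on $(-\infty,9]$ and $0$ on $[16,\infty)$. Let $\mathcal O\subset H$ be the open $1$-neighborhood of $F(B(\tilde x,3))$. For $h\in\mathcal O$, let $\mu_h$ be the probability measure on $B(\tilde x,5)$ proportional to $\chi(\|h-F(y')\|^2)\,dy'$. Define
\[
m(h)=\int F(y')\,d\mu_h(y'),\qquad \bar P(h)=\int P_{y'}\,d\mu_h(y').
\]

To estimate these maps, fix $y\in B(\tilde x,3)$. Translate the coordinates in $H$ so that $F(y)=0$, put $P=P_y$ and $P^\perp=I-P$, and consider $\|h\|<1$. By Lemma \ref{lem:embed}, the weight $\chi(\|h-F(\cdot)\|^2)$ equals $1$ on $B(y,\lambda)$ and vanishes at distance more than $11\lambda$ from $y$. By the Bishop--Gromov inequality, the density of $\mu_h$ and its first two derivatives in $h$ therefore have $L^1$ norm at most $C$.

If $\dis(y,y')\le11\lambda$, then $\|P_{y'}-P\|\le\tau$. Integrating $dF$ along a shortest geodesic gives also $\|F(y')\|\le C$ and $\|P^\perp F(y')\|\le C\tau$. Since $\mu_h$ has total mass one, the maps $m$ and $\bar P$ are smooth on the unit ball and satisfy
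\[
\|m\|_{C^2}\le C,\qquad \|P^\perp m\|_{C^2}\le C\tau,\qquad \|\bar P-P\|_{C^2}\le C\tau .
\]
The spectrum of the self-adjoint operator $\bar P(h)$ lies within $\tau$ of $\{0,1\}$. Let $\Pi(h)$ be the spectral projection for the part near $1$. Writing it as a Cauchy integral of the resolvent, we see that $\Pi$ is smooth and $\|\Pi-P\|_{C^2}\le C\tau$.

\emph{Step 2: a smooth submanifold.} Put
\[
Z=\{h\in\mathcal O:\ (I-\Pi(h))(h-m(h))=0\}.
\]
This set does not depend on $y$. We describe it near $F(y)=0$. Since $\|\Pi(h)-P\|<1$, the projection $P^\perp$ is injective on the image of $I-\Pi(h)$. So the equation of $Z$ is equivalent to
\[
P^\perp h=P^\perp m(h)+P^\perp(\Pi(h)-P)(h-m(h)).
\]
The right hand side has $C^2$ norm at most $C\tau$. By the contraction principle and the implicit function theorem, the part of $Z$ where $\|Ph\|<1/2$ and $\|P^\perp h\|<1/2$ is the graph of a smooth map over the ball of radius $1/2$ in $P(H)$, and this map has $C^2$ norm at most $C\tau$.

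Thus near $F(y)$ the set $Z$ is a smooth $n$-manifold whose second fundamental form has norm at most $C\tau$. By the Gauss equation, $|\sec_Z|\le1$ there if $\tau$ is small. The nearest point projection $\varpi$ onto $Z$ is defined and smooth on the ball $\|h\|<1/10$, and $\|d\varpi-P\|\le C\tau$ there. Consequently $\Theta=\varpi\circ F$ is a $C^1$ map on $B(\tilde x,3)$, and $\|d\Theta_y(v)\|$ lies between $(1-C\tau)|v|/\lambda$ and $(1+C\tau)|v|/\lambda$. So $\Theta$ is a local $C^1$ diffeomorphism into $Z$.

Use $\Theta$ to pull back the smooth structure of $Z$, and the metric of $Z$ multiplied by $\lambda^2$. We obtain on $B(\tilde x,3)$ a smooth structure which is $C^1$-compatible with the original one. We also obtain a metric $\hat g$, smooth in the new structure, with
\begin{equation}\label{eq:ghat}
(1-C\tau)g\le\hat g\le(1+C\tau)g,\qquad |\sec_{\hat g}|\le\lambda^{-2}.
\end{equation}

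\emph{Step 3: descent to $U$.} We return to the untranslated coordinates of $H$. If $\|h-F(y)\|<1$, then $m(h)$ and the image of $\Pi(h)$ lie in the subspace $L^2(B(y,2))$. Hence so does $h$ if it belongs to $Z$. Therefore the germ of $\Theta$ at $y$ is constructed inside this subspace, from the distances and the volume measure of $B(y,2)$ alone.

An isometry \eqref{eq:transition} induces a linear isometry $L^2(B(y,2))\to L^2(B(y',2))$ that intertwines the two constructions. So near $y$ it preserves the new smooth structures and the metrics $\hat g$. Every point of $U$ has a lift in $B(\tilde x,3)$ for one of the covers. Hence these structures descend to a smooth structure and a metric $\hat g$ on $U$ satisfying \eqref{eq:ghat}.

The identity map of $U$ is a $C^1$ diffeomorphism from the old smooth structure to the new one. It can be approximated in the strong $C^1$ topology by smooth diffeomorphisms \cite[Chapter 2]{Hir1976}. Let $\tilde g$ be the pullback of $\hat g$ by a sufficiently close approximation. For small $\tau$ we get $(1-\delta)g\le\tilde g\le(1+\delta)g$. Returning to the original scale, the theorem holds with $K=(20R/\lambda)^2$.
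\end{proof}

\section{Proof of the main theorem}\label{sec:proof}
We treat the two lower curvature bounds separately, and then derive the corollaries. Let $\varepsilon_1$ and $K$ be the constants of Theorem \ref{thm:smooth} for $\delta=1/2$.

\subsection{The case $D^2\sec\ge-\varepsilon$, $M$ is an infranilmanifold}
\begin{proof}
Let $\varepsilon<\varepsilon_1$, and rescale the metric so that $D^2=\varepsilon/\varepsilon_1$. Then $B(p,1)=M$ for every $p$, and we have $\sec\ge-\varepsilon_1$ and $\bar s\le\varepsilon_1$. Theorem \ref{thm:smooth} with $U=M$ gives a metric $\tilde g$ such that
\[
|\sec_{\tilde g}|\cdot\diam(M,\tilde g)^2\le2K\varepsilon/\varepsilon_1 .
\]
For small $\varepsilon$, Theorem \ref{thm:GR} applies to $\tilde g$. This proves (1).
\end{proof}

\subsection{The case $\sec\ge1$, the volume of $\widetilde M$ and $\pi_2(M)$}
\begin{proof}
The universal cover is compact and has the same average scalar curvature, so we may assume that $M$ is simply connected. Let $\mathbb F$ be a field and put $\beta=\dim(\pi_2(M)\otimes\mathbb F)$. The space of all paths from $x$ to $y$ is connected and has fundamental group $\pi_2(M)$. So its Betti numbers over $\mathbb F$ in degrees zero and one are $1$ and $\beta$.

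A geodesic of length greater than $\pi$ has index at least $n-1\ge2$. By \cite[\S17]{Mil1963}, for almost every $y$ the path space therefore has the homotopy type of a complex with $c_0(y,\pi)$ vertices and $c_1(y,\pi)$ edges. Hence
\[
c_0(y,\pi)-c_1(y,\pi)\le1-\beta .
\]
Proposition \ref{prop:count} with $\kappa=1$ and $r=L=\pi$ gives, for every $x$,
\begin{equation}\label{eq:pointwise}
(1-\beta)\vol(M)\ge\vol(\Sph^n)-E(x,\pi).
\end{equation}

We average this over $x$. By Liouville's theorem, for each $t$ the mean value of $\Ric(\Phi_t\theta,\Phi_t\theta)-(n-1)$ over the unit tangent bundle is $(\bar s-n(n-1))/n$. Moreover
\[
\begin{split}
\int_0^\pi\sin^{n-2}r\int_0^r\sin t\,\sin(r-t)\,dt\,dr
&=\frac12\int_0^\pi\sin^{n-2}r\,(\sin r-r\cos r)\,dr\\
&=\frac{n}{2(n-1)}\int_0^\pi\sin^{n-1}r\,dr ,
\end{split}
\]
where the last step is an integration by parts. So by \eqref{eq:E},
\[
\av_ME(\cdot,\pi)=\frac{\bar s-n(n-1)}{2(n-1)}\,\vol(\Sph^n).
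\]
Together with \eqref{eq:pointwise} this gives
\begin{equation}\label{eq:beta}
(1-\beta)\,\frac{\vol(M)}{\vol(\Sph^n)}\ \ge\ 1-\frac{\bar s-n(n-1)}{2(n-1)} .
\end{equation}
Since $\beta\ge0$, this proves (2).

If $\bar s<(n-1)(n+2)$, the right hand side of \eqref{eq:beta} is positive. Then $\beta=0$ for every field $\mathbb F$. The group $\pi_2(M)=H_2(M;\mathbb Z)$ is finitely generated, so it vanishes. This proves (3).
\end{proof}

\subsection{The case $\sec\ge1$, $\widetilde M$ is a sphere}
\begin{proof}
If $\bar s<n^2-1$, then $\vol(\widetilde M)>\vol(\Sph^n)/2$ by \eqref{eq:bishop}. By Bishop's inequality, a ball of radius $\pi/2$ has volume at most $\vol(\Sph^n)/2$. So $\diam(\widetilde M)>\pi/2$. By the theorem of Grove and Shiohama \cite{GS1977}, a closed manifold with $\sec\ge1$ and diameter greater than $\pi/2$ is homeomorphic to a sphere. This proves (4).

Chen, Rong and Xu \cite{CRX2019} proved that there is $\eta(n)>0$ such that a closed $n$-manifold with $\Ric\ge n-1$ and $\vol(\widetilde M)\ge(1-\eta(n))\vol(\Sph^n)$ is diffeomorphic to a spherical space form. By \eqref{eq:bishop}, this applies when $\bar s\le n(n-1)+2(n-1)\eta(n)$. This proves (5), the last part of Theorem \ref{thm:main}.
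\end{proof}

\subsection{The corollaries}
\begin{proof}[Proof of Corollary \ref{cor:F}]
Take $\varepsilon=\varepsilon_1$ and rescale so that $r=1$. If the second alternative fails, Theorem \ref{thm:smooth} gives a metric $\tilde g$ on $M$ with $|\sec_{\tilde g}|\le K$. Every $\tilde g$-ball of radius $1/2$ has volume at most $2^nv$. By volume comparison under the upper curvature bound, the injectivity radius of $\tilde g$ is everywhere at most $C(n)v^{1/n}$ when $v$ is small. By \cite{CG1990}, a closed manifold with $|\sec|\le K$ whose injectivity radius is everywhere less than a constant $c(n,K)>0$ admits an $F$-structure of positive rank.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:psc}]
Put $V=\scal+n(n-1)\varepsilon\ge0$ and $a=4(n-1)/(n-2)$. If the first eigenvalue of $-a\Delta+\scal$ is positive, then $g$ is conformal to a metric of positive scalar curvature. Otherwise the first eigenfunction $u>0$, normalized by $\av_Mu^2=1$, satisfies
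\[
a\av_M|\nabla u|^2+\av_M(Vu^2)\le n(n-1)\varepsilon .
\]
We may assume $\varepsilon\le1$. Then the first nonzero eigenvalue of the Laplacian is at least $c(n)>0$, by \cite{LY1980}. So $\av_M(u-\av_Mu)^2\le C(n)\varepsilon$. For small $\varepsilon$ it follows that $\av_Mu\ge3/4$, and that the set $\{u<1/2\}$ has volume at most $C(n)\varepsilon\vol(M)$. Using H\"older's inequality on this set, we get
\[
\bar s\le\av_MV\le4n(n-1)\varepsilon+C(n,p,\Lambda)\,\varepsilon^{1-1/p}.
\]
For small $\varepsilon$, part (1) of Theorem \ref{thm:main} shows that $M$ is diffeomorphic to an infranilmanifold.

An infranilmanifold has a parallelizable finite cover, so its $\hat A$-genus vanishes. A spin manifold with positive scalar curvature has $\hat A=0$ by the theorem of Lichnerowicz.
\end{proof}

\end{document}
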